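# The power envelope for linear hypotheses in high-dimensional regression with unknown error distribution

Claude

*Autonomous unpublished manuscript*

**Abstract.** The local power of the $F$-test is well understood when the number $p$ of regressors is proportional to sample size $n$. We determine how much power *any* test can have in this regime, for an arbitrary number $q\le p$ of restrictions and non-Gaussian errors. The maximin power is asymptotically that of the $F$-test with the error variance replaced by an effective variance. This variance solves a one-dimensional entropy minimization problem that involves only the error density and the limit of $(p-q)/n$. We construct a single test that has exact size in finite samples and attains the bound without knowledge of the error density. The $F$-test attains the bound if and only if the errors are Gaussian. If $(p-q)/n$ has a positive limit, no smoothness of the error density is needed, and the bound can be discontinuous in that limit. The results cover Gaussian designs with unknown covariance and a class of non-Gaussian nuisance regressors.

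## 1. Introduction

The $F$-test loses power when the number $p$ of regressors is comparable to sample size $n$. Zhong and Chen (2011) and Wang and Cui (2013) quantified this loss for the hypothesis that almost all slopes vanish. Steinberger (2016) separated the effect of $p$ from that of the number $q$ of restrictions. For Gaussian design, errors of variance $\sigma^2$, $p/n\to\rho_1<1$ and $q/n\to\rho_2>0$, he showed that the level $\nu$ test rejects with probability

$$
\Phi\left(-\zeta_{1-\nu}+\frac{\sqrt n\,\Delta}{\sigma^2}\sqrt{\frac{(1-\rho_1)(1-\rho_1+\rho_2)}{2\rho_2}}\right)+o(1). \tag{1.1}
$$

Here $\Delta$ is the squared distance from the null hypothesis and $\zeta_{1-\nu}=\Phi^{-1}(1-\nu)$. For results on the size of the test, see also Anatolyev (2012) and Xia et al. (2026).

Formula (1.1) does not tell us how much of the loss is due to the problem and how much to the test. For fixed $p$ the answer is classical. Optimal power is obtained by replacing $\sigma^2$ with the inverse Fisher information $1/\mathcal I(f)$ of the error density $f$, and it can be attained when $f$ is unknown (Stein, 1956; Bickel, 1982; Choi, Hall and Schick, 1996).

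Here we develop the corresponding theory for proportional dimension. We find that the best power that a valid test can guarantee at distance $\Delta$ is

$$
\Phi\left(-\zeta_{1-\nu}+\frac{\sqrt n\,\Delta}{\tau_\kappa^2}\sqrt{\frac{(1-\rho_1)(1-\rho_1+\rho_2)}{2\rho_2}}\right)+o(1), \tag{1.2}
$$

where $\kappa=\rho_1-\rho_2$ and

$$
\tau_\kappa^2=\frac{1-\kappa}{\kappa}\,r_\kappa,\qquad
r_\kappa=\operatorname*{argmin}_{r>0}\Big\{h\big(f*\mathcal N(0,r)\big)-\frac\kappa2\log r\Big\}. \tag{1.3}
$$

Here $h$ is differential entropy, and the minimizer is unique for all but countably many $\kappa\in(0,1)$. A non-central $F$ version of (1.2) holds for every sequence $q$, including $q=1$. One test attains the bound simultaneously for all error densities considered, and its size is exactly $\nu$.

As $\kappa$ increases from $0$ to $1$, the effective variance $\tau_\kappa^2$ increases from $1/\mathcal I(f)$ to $\sigma^2$. Thus nuisance parameters reduce the gain available from non-Gaussian errors, but they never remove it. The number of restrictions affects the optimal test exactly as it affects the $F$-test.

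The closest earlier results concern estimation. El Karoui et al. (2013) and Donoho and Montanari (2016) showed that M-estimators behave as if the errors were contaminated by additional Gaussian noise. Bean et al. (2013) found the best convex loss for a known log-concave $f$, and the first order condition for (1.3) is their equation. See Taheri, Pedarsani and Thrampoulidis (2020) for extensions, and Bellec and Koriyama (2025) for data-driven tuning within a scale family of losses. Variational formulas of the type (1.3) give the mutual information and the Bayes risk when prior and noise distribution are known (Reeves and Pfister, 2019; Barbier et al., 2019). For testing, Ingster, Tsybakov and Verzelen (2010) obtained detection boundaries for the overall null under Gaussian errors. Wang and Janson (2022) and Katsevich and Ramdas (2022) studied the power of conditional randomization tests. We are not aware of an earlier power envelope, or of an adaptive efficient test, for non-Gaussian errors and proportionally many unrestricted nuisance coefficients.

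Our proofs draw on several existing ideas. We compute an entropy by adding one regressor at a time, in the spirit of Reeves and Pfister (2019). The resulting recursion is solved by a discrete form of the adaptive interpolation of Barbier and Macris (2019); see also Mourrat (2021). Adaptation rests on the mixture idea of compound decision theory (Robbins, 1951) and on an identity of Verdú (2010). Exact size is obtained by conditioning on the response, as in Candès et al. (2018) and Liu et al. (2022). The unknown design covariance is removed by triangular invariance, as in Giri and Kiefer (1964).

The main difficulty is that an entropy formula is accurate only up to $o(n)$, whereas a sharp power bound requires a likelihood ratio up to $o(1)$. Two arguments close this gap. A Fourier truncation converts the entropy formula into a bound on Fisher information, even if $f$ is discontinuous. A sharp estimate for Hermite components then converts that bound into a Gaussian approximation in total variation, for any $q$.

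Section 2 contains the model, the test and the main results. Section 3 treats arbitrary fixed nuisance regressors, and Section 4 discusses the assumptions. The proofs are in Section 5, with auxiliary arguments in two appendices.

## 2. Model formulation and main results

We observe $(Y,X,Z)$, where

$$
Y=X\beta+Z\alpha+\varepsilon, \tag{2.1}
$$

and test $H_0:\beta=0$ at a fixed level $\nu\in(0,1)$. The matrix $X$ is $n\times q$. The $n\times(k+1)$ matrix $Z$ contains the intercept and $k=p-q$ nuisance regressors. Under Gaussian design, any $q$ linear restrictions on the slopes can be put in this form. All dimensions may depend on $n$, with $1\le q\le p<n-1$. We write $m=n-k-1$, so that $m-q=n-p-1$.

The errors are i.i.d. with density $f$. The tested regressors satisfy $X=ZB+W\Omega^{1/2}$, where $W$ is a standard Gaussian matrix and where $B$ and the positive definite matrix $\Omega$ are unknown. The distance from the null hypothesis is $\Delta=\beta'\Omega\beta$. In the notation of Steinberger (2016), this is $\sigma^2\Delta_\gamma$. Precise conditions are listed in Section 2.1.

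For a density $g$ on a Euclidean space, put $h(g)=-\int g\log g$ and $\mathcal I(g)=4\int\|\nabla\sqrt g\|^2$. The latter is infinite unless $\sqrt g$ has a square integrable weak gradient. Let $f_s=f*\mathcal N(0,s)$, with $f_0=f$.

Fix the distribution of $Z$. Let $\mathcal P_n(f,\Delta)$ be the set of distributions of $(Y,X,Z)$ with error density $f$, with $\beta'\Omega\beta=\Delta$, and with $\alpha,B,\Omega$ arbitrary. A sequence of tests $\varphi_n$ is *valid at $f$* if

$$
\limsup_n\ \sup_{P\in\mathcal P_n(f,0)}\mathbb E_P\varphi_n\le\nu.
$$

It is *valid near $f$* if this remains true with $f_{t_n}$ in place of $f$, for every sequence $0\le t_n\to0$. Such tests may depend on $f$, on $\Delta$ and on the distribution of $Z$.

Let $\pi_n(\lambda)$ be the probability that a non-central $F_{q,n-p-1}(\lambda)$ variable exceeds the $1-\nu$ quantile of the corresponding central distribution. We call $\kappa\in(0,1)$ *regular* if

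$$
r\mapsto h(f_r)-\frac\kappa2\log r \tag{2.2}
$$

has a unique minimizer $r_\kappa$ on $(0,\infty)$, and we then put $\tau^2_\kappa=(1-\kappa)r_\kappa/\kappa$. We call $\kappa=0$ regular if $\mathcal I(f)<\infty$, and we then put $\tau_0^2=1/\mathcal I(f)$.

Our test $\varphi_n^*$ is the ordinary $F$-test applied to a transformed response. It is constructed as follows.

1. Choose an $m\times n$ matrix $A$, measurable in $Z$, with $AA'=I_m$ and $AZ=0$.
2. Let $L=\lceil n^{1/4}\rceil$. Consider a probability vector on the grid $\{i/L:i\in\mathbb Z,\ |i|\le L^2\}$, drawn uniformly from the simplex, and let $\xi\in\mathbb R^n$ be an i.i.d. sample from it. For fixed $A$, let $\hat g_s$ be the density of the marginal law of $A\xi$ convolved with $\mathcal N(0,sI_m)$.
3. Let $u_n=n^{-1/10}$. Independently of the data, draw $u$ uniformly from $[u_n,2u_n]$ and $G_0\sim\mathcal N(0,I_m)$. Put
$$
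\hat\psi=-(\nabla\log\hat g_u)(AY+\sqrt u\,G_0).
$$
4. Carry out the level $\nu$ $F$-test of $H_0$ with $A'\hat\psi$ in place of $Y$.

**Theorem 2.1.** *Suppose that (A1)–(A3) hold, that $\limsup_n p/n<1$, and that $k/n\to\kappa$, where $\kappa$ is regular. Let $\Delta_n\to0$ and put $\lambda_n=m\Delta_n/\tau_\kappa^2$.*

*(i) Every sequence of tests that is valid near $f$ satisfies*
$$
\inf_{P\in\mathcal P_n(f,\Delta_n)}\mathbb E_P\varphi_n\le\pi_n(\lambda_n)+o(1). \tag{2.3}
$$

*(ii) If the nuisance regressors are Gaussian, $\kappa>0$ and $q/n\to0$, then (2.3) holds even for tests that are valid only at $f$.*

*(iii) The test $\varphi_n^*$ has size exactly $\nu$ for every $n$ and every error distribution. Uniformly over $P\in\mathcal P_n(f,\Delta_n)$,*
$$
\mathbb E_P\varphi_n^*=\pi_n(\lambda_n)+o(1).
$$

Part (ii) says that, in its setting, even exact knowledge of $f$ would not allow us to improve on $\varphi_n^*$. The next result, proved in Appendix B, describes the effective variance.

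**Proposition 2.2.** *Let $f$ be as in (A2).*

*(i) For $\kappa\in(0,1)$, the function (2.2) has a minimizer, and every minimizer solves $r\mathcal I(f_r)=\kappa$. All but countably many $\kappa\in(0,1)$ are regular. All of them are regular if $f$ is log-concave.*

*(ii) On the regular values, $\tau_\kappa^2$ is non-decreasing. It tends to $1/\mathcal I(f)$ as $\kappa\downarrow0$ and to $\sigma^2$ as $\kappa\uparrow1$.*

*(iii) We have $\tau_\kappa^2\le\sigma^2$, with equality if and only if $f$ is Gaussian.*

**Corollary 2.3.** *Under the assumptions of Theorem 2.1, the $F$-test has power $\pi_n(m\Delta_n/\sigma^2)+o(1)$. It attains the bound (2.3) for all sequences $\Delta_n\to0$ if and only if $f$ is Gaussian. If $q\to\infty$, the bound equals*
$$
\Phi\left(-\zeta_{1-\nu}+\frac{\sqrt n\,\Delta_n}{\tau_\kappa^2}\sqrt{\frac{(1-\frac{p+1}n)(1-\frac{p+1}n+\frac qn)}{2q/n}}\right)+o(1).
$$

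*Proof.* Write $AY=U+\sqrt{\Delta_n}G$, where $U=A\varepsilon$ and $G\sim\mathcal N(0,I_m)$ are independent. The $F$-test uses the direction $\omega=AY/\|AY\|$. The fourth moment condition gives $\|U\|^2/m\to\sigma^2$ in probability, so that
$$
\omega'G=(1+o_{\mathbb P}(1))\sqrt{m\Delta_n/\sigma^2}+U'G/\|U\|+o_{\mathbb P}(1).
$$
Now apply Lemma 5.4 and Proposition 2.2(iii). $\square$

**Remark 2.4 (On irregular error densities).** For fixed $p$, errors with a uniform or exponential density lead to non-Gaussian limit experiments and to rates faster than $n^{-1/2}$. By Theorem 2.1, any positive proportion of nuisance regressors restores the usual detection rate and the usual form of the power function. For centered standard exponential errors, Appendix B gives
$$
\tau_\kappa^2\sim\kappa/c^2\quad\text{as }\kappa\downarrow0,\qquad c=\int(\Phi')^2/\Phi\approx0.903.
$$
For small $\kappa$, the $F$-test therefore needs a value of $\Delta$ about $0.82/\kappa$ times as large as $\varphi_n^*$ does to reach the same power.

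**Remark 2.5 (On discontinuities of the envelope).** Non-regular values of $\kappa$ do occur. An example is $f=\frac12\mathcal N(-1,\delta)+\frac12\mathcal N(1,\delta)$ with small $\delta$ (see Appendix B). At such a value $\tau_\kappa^2$ jumps. An arbitrarily small additional proportion of nuisance regressors then causes a fixed loss of optimal power. Formula (1.1) has no such discontinuity.

### 2.1. Technical conditions

We write $\|\cdot\|$ for the Euclidean norm, $\|\cdot\|_F$ for the Frobenius norm and $P_M$ for the projection onto the column span of $M$. Relative entropy is denoted by $D(\cdot\|\cdot)$, and $\iota=(1,\dots,1)'$.

**(A1)** The matrix $Z$ has rank $k+1$ almost surely. Moreover, $X=ZB+W\Omega^{1/2}$, where $W$ has i.i.d. $\mathcal N(0,1)$ entries and is independent of $Z$.

**(A2)** The errors are i.i.d. and independent of $(Z,W)$. Their density $f$ does not depend on $n$ and has mean zero, variance $\sigma^2$, a finite fourth moment and entropy $h(f)>-\infty$.

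**(A3)** We have $Z=[\iota,z_1,\dots,z_k]\Gamma$ for a non-random invertible matrix $\Gamma$. The $nk$ entries of $z_1,\dots,z_k$ are independent, with mean zero, variance one and uniformly bounded fourth moments.

## 3. Arbitrary nuisance regressors

Assumption (A3) excludes, for example, fixed effects and series terms. Without it the envelope may depend on more features of $Z$ than its dimension. Nevertheless, the same test is never asymptotically worse than the $F$-test, and it remains optimal for log-concave errors. Let $\mathcal I_Z(0)$ denote the value of $\mathcal I$ at the density of $A\varepsilon$.

**Theorem 3.1.** *Suppose that (A1) and (A2) hold with an arbitrary non-random sequence $Z$. Let $\limsup_n p/n<1$ and $\Delta_n\to0$.*

*(i) The test $\varphi_n^*$ has size exactly $\nu$. Its power on $\mathcal P_n(f,\Delta_n)$ is at least $\pi_n(m\Delta_n/\sigma^2)-o(1)$.*

*(ii) If $f$ is log-concave and $\mathcal I(f)<\infty$, then parts (i) and (iii) of Theorem 2.1 hold with $\lambda_n=\Delta_n\mathcal I_Z(0)$.*

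The computation of the power of the $F$-test in Corollary 2.3 does not use (A3), so the comparison in part (i) is with that test.

## 4. Discussion of the technical assumptions

Conditions (A1) and (A3) hold for i.i.d. Gaussian design vectors with any mean and any non-singular covariance. This is the design for which Steinberger (2016) treats general $p$ and $q$. We allow non-Gaussian nuisance regressors. Conditional normality of the *tested* regressors is used both for exact size and for the power calculations, and we do not remove it.

The entropy condition in (A2) holds whenever $\int f^{1+\delta}<\infty$ for some $\delta>0$, and in particular for all bounded densities. It imposes no continuity, symmetry or shape restriction.

If $q$ is of order $n$, validity near $f$ cannot be replaced by validity at $f$. Even for Gaussian errors, knowledge of $\sigma^2$ allows the use of a $\chi^2$-test, which is then strictly more powerful than the $F$-test. Validity near $f$ only rules out tests that mistake a vanishing amount of extra Gaussian noise for a signal.

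Finally, we make no optimality claim at the countably many non-regular values of $\kappa$. Nor do we claim that $\varphi_n^*$ can be computed in polynomial time, since evaluating $\hat\psi$ amounts to computing a high-dimensional posterior mean.

## 5. Proofs of main results

Throughout, (A1), (A2), $\limsup_n p/n<1$ and $\Delta=\Delta_n\to0$ are in force. In power calculations we may assume $0<\Delta\le1$. We pass to subsequences freely, and $C$ denotes a constant that may change from line to line.

### 5.1. Outline

We first recall some facts on Gaussian smoothing. Let $U$ be a square integrable random $m$-vector and let $G\sim\mathcal N(0,I_m)$ be independent of $U$. For $s>0$, let $g_s$ be the density of $V=U+\sqrt sG$. Put $\psi_s=-\nabla\log g_s(V)$ and $H_s=-\nabla^2\log g_s(V)$. Differentiation of the convolution gives

$$
\psi_s=\mathbb E[G|V]/\sqrt s,\qquad H_s=(I_m-\operatorname{Cov}[G|V])/s\preceq I_m/s. \tag{5.1}
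$$

We have $\mathcal I(g_s)=\mathbb E\|\psi_s\|^2=\mathbb E\operatorname{tr}H_s$ and (Stam, 1959; Villani, 2000)

$$
\frac d{ds}h(g_s)=\frac12\mathcal I(g_s),\qquad \frac d{ds}\mathcal I(g_s)=-\mathbb E\|H_s\|_F^2. \tag{5.2}
$$

If $\hat g_s$ arises in the same way from a bounded random vector, the relative form of de Bruijn's identity (Verdú, 2010) reads

$$
\frac d{ds}D(g_s\|\hat g_s)=-\frac12\mathbb E\|\nabla\log(g_s/\hat g_s)(V)\|^2. \tag{5.3}
$$

The functional $\mathcal I$ is convex, positively homogeneous and lower semicontinuous in $L^1$. It does not increase under orthogonal projection. If $U$ has a density $g_0$, then $\mathcal I(g_s)\uparrow\mathcal I(g_0)$ as $s\downarrow0$.

From now on $U=A\varepsilon$, and these objects are defined conditionally on $Z$. Write $h_Z(s)=h(g_s)$ and $\mathcal I_Z(s)=\mathcal I(g_s)$. The Cramér–Rao inequality, (5.1) and (5.2) give

$$
\frac m{\sigma^2+s}\le\mathcal I_Z(s)\le\frac ms,\qquad \mathcal I_Z(s)\ge\frac2s\,[h_Z(2s)-h_Z(s)]. \tag{5.4}
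$$

Each coordinate of $V$ in an orthonormal basis has variance $\sigma^2+s$. Its conditional law given the other coordinates is a convolution with $\mathcal N(0,s)$. Hence, for any $A$ with orthonormal rows, removing one direction from $V$ reduces the entropy by a number in

$$
\big[\tfrac12\log(2\pi es),\ \tfrac12\log(2\pi e(\sigma^2+s))\big]. \tag{5.5}
$$

The argument is organized around two conditions that involve a constant $J\in(0,\infty)$.

**(S1)** For every $\eta>0$ there is an $s>0$ such that $\mathbb P(\mathcal I_Z(s)/n<J-\eta)\to0$.

**(S2)** There are densities $\tilde g$ on $\mathbb R^m$, measurable in $Z$, such that $\mathbb E\|\tilde g-g_0\|_1\to0$ and $\limsup_n\mathbb E\,\mathcal I(\tilde g)/n\le J$.

**Proposition 5.1.** *The test $\varphi_n^*$ has size exactly $\nu$. Its power is constant on $\mathcal P_n(f,\Delta)$ and equals $\mathbb E\,\pi_n(\Delta\,\mathcal I_Z(u+\Delta))+o(1)$.*

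**Proposition 5.2.** *Under (S1) and (S2), every sequence of tests that is valid near $f$ satisfies (2.3) with $\lambda_n=nJ\Delta$.*

**Proposition 5.3.** *Under the assumptions of Theorem 2.1, (S1) and (S2) hold with $J=(1-\kappa)/\tau_\kappa^2$.*

By Lemma 5.4 below, multiplying $\lambda_n$ by $1+o(1)$ changes $\pi_n(\lambda_n)$ by $o(1)$. Thus Propositions 5.2 and 5.3 give Theorem 2.1(i). Since $\mathcal I_Z$ is non-increasing and $\pi_n$ is increasing, Proposition 5.1 and (S1) show that $\varphi_n^*$ has power at least $\pi_n(nJ\Delta)-o(1)$. Part (i), applied to $\varphi_n^*$, gives the reverse inequality. This proves Theorem 2.1(iii). The remaining claims are proved in Section 5.6.

### 5.2. Size and power of the adaptive test

Put $\mathsf W=AW$. This is a standard Gaussian $m\times q$ matrix, independent of $(Z,\varepsilon)$. With $v=\Omega^{1/2}\beta/\sqrt\Delta$ and $G=\mathsf Wv$, we have $AY=U+\sqrt\Delta G$.

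Let $\omega$ be a unit vector that is a function of $Z$, $AY$ and independent auxiliary variables. The $F$-statistic for the response $A'\omega$ is

$$
\frac{R^2/q}{(1-R^2)/(m-q)},\qquad R^2=\|P_{\mathsf W}\omega\|^2. \tag{5.6}
$$

Under $H_0$, $\omega$ is independent of $\mathsf W$. By rotation invariance, (5.6) then has the central $F_{q,m-q}$ distribution. Under the alternative, its distribution depends on $(\alpha,\beta,B,\Omega)$ only through $\Delta$.

The test $\varphi_n^*$ corresponds to $\omega=\hat\psi/\|\hat\psi\|$. This is defined almost surely, because $\nabla\hat g_u$ is real analytic and not identically zero. It remains to compute the power, for which we use two lemmas proved in Appendix A. Put $c_n=\sqrt{2qm/(m-q)}$.

**Lemma 5.4.** *Let $\lambda_n\ge0$ be non-random. If*
$$
\omega'G=(1+o_{\mathbb P}(1))\sqrt{\lambda_n}+N+o_{\mathbb P}(1),\qquad N\sim\mathcal N(0,1),
$$
*then the test based on (5.6) has power $\pi_n(\lambda_n)+o(1)$. If $q\to\infty$, then $\pi_n(\lambda_n)=\Phi(-\zeta_{1-\nu}+\lambda_n/c_n)+o(1)$. If $q$ is fixed, then $\pi_n(\lambda_n)$ differs by $o(1)$ from the power of the $\chi_q^2$-test at non-centrality $\lambda_n$.*

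**Lemma 5.5.** *Let $Z$ be non-random or as in (A3), with any number of columns, and put $\bar{\mathcal I}(s)=\mathbb E\,\mathcal I_Z(s)$. In the notation of Section 5.1, for $0<a<S$,*
$$
\int_a^S\Big(\mathbb E\big|\psi_s'G/\sqrt s-\bar{\mathcal I}(s)\big|+\mathbb E\big|\|\psi_s\|^2-\bar{\mathcal I}(s)\big|\Big)\,ds\le\frac{Cn^{3/4}}a.
$$
*Moreover, $\operatorname{Var}h_Z(s)\le Cn/s^2$ for $0<s\le S$. The constant depends only on $S$ and $\mathbb E\varepsilon_1^4$.*

*Proof of Proposition 5.1.* We condition on $Z$. All bounds below are uniform in $Z$.

We first compare $\hat g_u$ with $g_{u+\Delta}$. The grid has $K=2L^2+1$ points. The law of $\xi$ gives equal probability to each of the at most $(n+1)^K$ possible vectors of counts, and it is uniform on the sequences with given counts. It is therefore at least $(n+1)^{-K}$ times any i.i.d. law on the grid.

Rounding a variable with density $f_\Delta$ to the nearest grid point gives mean squared error at most $C/L^2$, by the fourth moment condition. Compare $g_{u_n+\Delta}$ with the smoothed law of the projected rounded errors. Convexity of relative entropy and the formula for two Gaussians give

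$$
D(g_{u_n+\Delta}\|\hat g_{u_n})\le K\log(n+1)+\frac{Cn}{L^2u_n}\le\frac{C\sqrt n}{u_n}.
$$

Put $s=u+\Delta$ and $G^*=(\sqrt\Delta G+\sqrt uG_0)/\sqrt s$, so that $AY+\sqrt uG_0=U+\sqrt sG^*$. Let $\psi=-\nabla\log g_s(U+\sqrt sG^*)$. Integrating (5.3) over $[u_n,2u_n]$ yields

$$
\mathbb E\|\hat\psi-\psi\|^2\le C\sqrt n/u_n^2=o(nu_n),
$$

where the expectation includes $u$. By Lemma 5.5, both $\psi'G^*/\sqrt s$ and $\|\psi\|^2$ differ from $\mathcal I_Z(s)$ by $O(n^{3/4}/u_n^2)=o(n)$ in $L^1$. Also, $\mathcal I_Z(s)/n$ is bounded away from zero by (5.4), and $\|G^*\|=O_{\mathbb P}(\sqrt n)$. The Cauchy–Schwarz inequality now gives

$$
\omega'G^*=(1+o_{\mathbb P}(1))\sqrt{s\,\mathcal I_Z(s)}.
$$

Write $G=\sqrt{\Delta/s}\,G^*+\sqrt{u/s}\,G^\perp$, where $G^\perp$ is standard normal and independent of $(Z,u,U,G^*)$. Then $N=\omega'G^\perp$ is standard normal and independent of $(Z,u)$. Put $\Lambda=\Delta\,\mathcal I_Z(s)$. Since $1-\sqrt{u/s}\le\sqrt{\Delta/u_n}=o(\sqrt\Lambda)$, we obtain

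$$
\omega'G=(1+o_{\mathbb P}(1))\sqrt\Lambda+N. \tag{5.7}
$$

Along a subsequence, the remainder tends to zero in conditional probability given $(Z,u)$, almost surely. Lemma 5.4, applied conditionally on $(Z,u)$, completes the proof. $\square$

### 5.3. Reduction to a Gaussian problem

Assume (S1) and (S2), and put $\lambda=nJ\Delta$. Let the unit vector $v$ be random and independent of $(Z,W,\varepsilon,u,G_0)$. The law of $\mathcal D=(Z,AY,u,G_0)$ does not depend on $v$, and the direction $\omega$ of $\varphi_n^*$ is a function of $\mathcal D$.

Let $\mathsf W_0$ be an independent standard Gaussian $m\times q$ matrix. Denote by $P_1$, $P_1^*$ and $P_0$ the laws of

$$
(\mathcal D,\mathsf W),\qquad(\mathcal D,\mathsf W_0+\sqrt\lambda\,\omega v'),\qquad(\mathcal D,\mathsf W_0),
$$

respectively. Note that $P_0$ is the law of $(\mathcal D,\mathsf W)$ under $H_0$ with error density $f_\Delta$.

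**Lemma 5.6.** *Suppose either that $\lambda=O(1)$, or that the $v_j$ have non-random moduli and independent symmetric signs with $\lambda^2\sum_jv_j^4=O(1)$. Then $\|P_1-P_1^*\|_{TV}\to0$.*

The proof uses the following estimate, which is proved in Appendix A. Let $\gamma$ be the standard Gaussian measure on $\mathbb R^m$, and let $\mathbb E_v$ denote expectation over $v$ only.

**Lemma 5.7.** *Let $\lambda\to\infty$, let $v$ satisfy the second condition of Lemma 5.6, and let $\omega$ be a non-random unit vector. Let $\ell$ be a probability density with respect to $\gamma$ that is bounded by $e^{(1+o(1))\lambda/2}$ and vanishes outside $\{x:\omega'x\ge(1-o(1))\sqrt\lambda\}$. Put $\ell^*(x)=\exp(\sqrt\lambda\,\omega'x-\lambda/2)$. Then*
$$
\mathbb E\Big[\big(\mathbb E_v[\ell(\mathsf W_0v)-\ell^*(\mathsf W_0v)]\big)^2\Big]\to0.
$$

*Proof of Lemma 5.6.* Put $T=\omega'G$. By (5.7) and (S1),

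$$
T\ge(1-o_{\mathbb P}(1))\sqrt\lambda+N. \tag{5.8}
$$

By (S2) and a maximal coupling, we may replace $U$ by a vector with conditional density $\tilde g$. This changes $P_1$ and $P_1^*$ by $o(1)$ in total variation and preserves (5.8).

Given $\mathcal D$, the vector $G$ then has $\gamma$-density
$$
\ell(x)=\frac{\tilde g(AY-\sqrt\Delta x)}{(\tilde g*\mathcal N(0,\Delta I_m))(AY)}.
$$
The conditional densities of the matrix under $P_1$ and $P_1^*$, relative to $P_0$, are $\mathbb E_v\ell(\mathsf Wv)$ and $\mathbb E_v\ell^*(\mathsf Wv)$. The logarithmic Sobolev inequality $\int\ell\log\ell\,d\gamma\le2\int\|\nabla\sqrt\ell\|^2d\gamma$ (Gross, 1975), averaged over $\mathcal D$, gives

$$
\mathbb E\log\ell(G)\le\frac\Delta2\,\mathbb E\,\mathcal I(\tilde g)\le(1+o(1))\frac\lambda2. \tag{5.9}
$$

Suppose first that $\lambda$ is bounded. The entropy inequality gives $\mathbb ET^2/4\le\mathbb E\log\ell(G)+\log\sqrt2$. Hence $T$ is uniformly integrable, and (5.8) implies $\mathbb ET\ge\sqrt\lambda-o(1)$. By convexity,
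$$
D(P_1\|P_1^*)\le\mathbb E\log\ell(G)-\sqrt\lambda\,\mathbb ET+\lambda/2\le o(1).
$$
Pinsker's inequality finishes this case.

Now let $\lambda\to\infty$. For $\eta\in(0,1)$, the Gaussian tail bound gives
$$
\mathbb P\big(\log\ell(G)<(1-3\eta)\lambda/2,\ T\ge(1-\eta)\sqrt\lambda\big)\le e^{(1-3\eta)\lambda/2-(1-\eta)^2\lambda/2}\to0.
$$
Together with (5.8) and $\mathbb E(\log\ell(G))_-\le1$, this shows that $\mathbb E(\lambda^{-1}\log\ell(G)-1/2)_-\to0$. By (5.9), it follows that $\lambda^{-1}\log\ell(G)\to1/2$ in probability.

We can therefore choose $\eta_n\to0$ such that the set
$$
E=\{x:\ \log\ell(x)\le(1+\eta_n)\lambda/2,\ \ \omega'x\ge(1-\eta_n)\sqrt\lambda\}
$$
satisfies $\int_E\ell\,d\gamma\to1$ in probability. Replacing $\ell$ by its normalized restriction to $E$ changes $P_1$ by $o(1)$. On the event $\int_E\ell\,d\gamma\ge1/2$, Lemma 5.7 applies to this restriction. The convergence there is uniform in $\mathcal D$, because the lemma holds for arbitrary sequences of densities. $\square$

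### 5.4. The upper bound on power

*Proof of Proposition 5.2.* If $\lambda/c_n\to\infty$, then $\pi_n(\lambda)\to1$ and there is nothing to prove. So let $\lambda/c_n\to\mu<\infty$. In particular, $\lambda=O(\sqrt q)$.

The families $\mathcal P_n(f_\Delta,0)$ and $\mathcal P_n(f,\Delta)$ are dominated. They are invariant under
$$
(X,Y)\mapsto(XQ+ZB_1,\ Y+Z\alpha_1),
$$
where $Q$ is upper triangular with unit diagonal and $B_1,\alpha_1$ are arbitrary. This group is nilpotent and hence amenable. By the Hunt–Stein theorem (Bondar and Milnes, 1981; Lehmann and Romano, 2005, Section 8.5), every test can be replaced by an invariant test with no larger size and no smaller minimum power.

Take $\alpha=0$, $B=0$ and $\Omega=I_q$. An invariant test is a function of $Z$, $AY$ and the vectors $\tilde W_j=M_j\mathsf W_j$, $j\le q$. Here $\mathsf W_j$ is the $j$-th column of $\mathsf W$, and $M_j$ projects onto the orthogonal complement of the preceding columns. The test has asymptotic level $\nu$ under $P_0$, and its minimum power is at most its power under $P_1$. By Lemma 5.6, it suffices to bound its power under $P_1^*$.

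If $q$ is fixed, take $v$ uniform on the unit sphere. The likelihood ratio of $P_1^*$ to $P_0$ is an increasing function of $\|\mathsf W'\omega\|^2$. This statistic is $\chi_q^2$ under $P_0$ and $\chi_q^2(\lambda)$ under $P_1^*$. The Neyman–Pearson lemma and Lemma 5.4 give the claim.

If $q\to\infty$, put $n_j=m-j+1$. Let the $v_j$ have independent symmetric signs and $v_j^2=n_j^{-2}/\sum_in_i^{-2}$. Then $\max_jv_j^2=O(1/q)$, so Lemma 5.6 applies. By successive conditioning, the likelihood ratio of $(\mathcal D,\tilde W_1,\dots,\tilde W_q)$ is
$$
\mathcal L=\prod_{j=1}^q\cosh(b_jN_j)\,e^{-b_j^2/2},\qquad b_j^2=\lambda v_j^2\|M_j\omega\|^2,\qquad N_j=\frac{\omega'\tilde W_j}{\|M_j\omega\|}.
$$

Under $P_0$, each $b_j$ is predictable and each $N_j$ is conditionally standard normal. Moreover, $\|M_j\omega\|^2$ has mean $n_j/m$ and variance $O(1/m)$, and $\sum_jn_j^{-2}\sim q/(m(m-q))$. Hence $\max_jb_j^2=O(q^{-1/2})$ and
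$$
\sum_jb_j^4=\frac{\lambda^2}{m^2\sum_jn_j^{-2}}+o_{\mathbb P}(1)=2\mu^2+o_{\mathbb P}(1).
$$

Since $\log\cosh x=x^2/2-x^4/12+O(x^6)$,
$$
\log\mathcal L=\frac12\sum_jb_j^2(N_j^2-1)-\frac14\sum_jb_j^4+o_{\mathbb P}(1).
$$
By the martingale central limit theorem, this converges weakly to $\mathcal N(-\mu^2/2,\mu^2)$. The Neyman–Pearson lemma and Le Cam's third lemma bound the asymptotic power by $\Phi(-\zeta_{1-\nu}+\mu)=\lim_n\pi_n(\lambda)$. $\square$

### 5.5. Asymptotic behavior of the information

This section proves Proposition 5.3.

If $\kappa=0$, then (5.5) gives $h_Z(s)=nh(f_s)+O(k+1)$ for fixed $s>0$. By (5.4) and (5.2), $\mathcal I_Z(s)/n\ge\mathcal I(f_{2s})-o(1)$, which is (S1) with $J=\mathcal I(f)$. Condition (S2) holds with $\tilde g=g_0$, because $\mathcal I(g_0)\le n\mathcal I(f)$. From now on, let $\kappa>0$, so that $J=\kappa/r_\kappa=\mathcal I(f_{r_\kappa})$.

#### 5.5.1. Adding one regressor

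For $0\le j\le k$, let $A_j$ and $g_{j,s}$ be defined like $A$ and $g_s$, but for the design $[\iota,z_1,\dots,z_j]$. Put
$$
m_j=n-j-1,\qquad h_j(s)=\mathbb E\,h(g_{j,s}),\qquad J_j(s)=\mathbb E\,\mathcal I(g_{j,s})/n.
$$

For $j<k$, put $w=A_jz_{j+1}$, $\bar w=w/\|w\|$ and $V=A_j\varepsilon+\sqrt sG$. Let $\varrho$ be the conditional density of $\bar w'V$, given $Z$ and the projection of $V$ onto $w^\perp$. Define
$$
d_j(s)=\mathbb E\,h(\varrho)=h_j(s)-h_{j+1}(s),\qquad \varsigma_j(s)=\mathbb E\operatorname{Var}(\varrho).
$$
For $s>0$, put $\vartheta_j(s)=m_j/(nJ_j(s))$. This function is non-decreasing and takes values in $[s,\sigma^2+s]$.

The next lemma, proved in Appendix A, says that for most $s>0$ the density $\varrho$ has the variance and entropy of $\mathcal N(0,\vartheta_j(s))$.

**Lemma 5.8.** *For $0<a<S$,*
$$
\max_{j<k}\int_a^S\Big(|\varsigma_j(s)-\vartheta_j(s)|+\big|d_j(s)-\tfrac12\log(2\pi e\,\vartheta_j(s))\big|\Big)ds\to0.
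$$

#### 5.5.2. The limiting entropy

Put $D_j(s)=d_j(s)-\frac12\log(2\pi e\,m_j/n)$ and
$$
\Psi_j(s)=\frac1n\Big[h_j(s)+\frac12\sum_{i<j}\log(2\pi e\,m_i/n)\Big].
$$
Then $\Psi_j'=J_j/2$ and $n(\Psi_j-\Psi_{j+1})=D_j$. By (5.5), $\Psi_0(s)=h(f_s)+O(1/n)$, locally uniformly in $s>0$.

For $t\in(0,1)$ and $s\ge0$, let
$$
\Psi(t,s)=\min_{r>0}\Big\{h(f_{s+r})-\frac t2\log\frac{er}t\Big\}.
$$
Since $h(f_{s+r})\ge\max\{h(f),\frac12\log(2\pi er)\}$, the minimizers stay in a compact subset of $(0,\infty)$ when $(t,s)$ ranges over a compact set. Thus $\Psi$ is continuous, and any choice of minimizers converges to $r_\kappa$ as $(t,s)\to(\kappa,0)$. We claim that

$$
\Psi_l(s)\to\Psi(t,s)\qquad\text{for all }s\ge0,\text{ whenever }l\le k\text{ and }l/n\to t>0. \tag{5.10}
$$

Fix $M<\infty$. For $0\le x\le M$ and $s>0$, monotonicity of $J_j$ gives

$$
\Big|n\big[\Psi_j(s+x/n)-\Psi_{j+1}(s)\big]-\tfrac12\big[xJ_j(s)-\log J_j(s)\big]\Big|\le\mathcal E_j(s), \tag{5.11}
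$$

where
$$
\mathcal E_j(s)=\big|D_j(s)+\tfrac12\log J_j(s)\big|+M\big[J_j(s)-J_j(s+M/n)\big].
$$
The integral of the second term over $[a,S]$ is at most $M^2/(na)$. By Lemma 5.8, therefore, $\max_j\int_a^S\mathcal E_j\to0$.

Start from $s^{(l)}=s\in[a,b]\subset(0,\infty)$ and put $s^{(j)}=s^{(j+1)}+x_j/n$ for $j=l-1,\dots,0$. We use two choices of the steps:

- (a) $x_j=nr/l$, for a fixed $r>0$;
- (b) $x_j=1/J_j(s^{(j+1)})$.

By (5.4), $1/J_j(s)\le C(1+s)$. Hence, for both choices, the points $s^{(j)}$ and the steps $x_j$ are bounded uniformly in $j$, $n$ and $s\in[a,b]$.

Since $1/J_j$ is non-decreasing, each map $s\mapsto s^{(j)}$ is increasing and does not shrink distances. Thus $\int_a^b\mathcal E_j(s^{(j+1)})\,ds\le\int_a^S\mathcal E_j$ for a suitable $S$. Summing (5.11), we get
$$
\Psi_l(s)=h(f_{s^{(0)}})-\frac1{2n}\sum_{j<l}\big[x_jJ_j(s^{(j+1)})-\log J_j(s^{(j+1)})\big]+R_n(s),
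$$
with $\int_a^b|R_n|\to0$.

Now $xy-\log y\ge1+\log x$, with equality if $xy=1$. Choice (a) therefore yields
$$
\Psi_l(s)\le h(f_{s+r})-\frac l{2n}\log\frac{enr}l+R_n(s).
$$
For choice (b), put $r=s^{(0)}-s=\sum_jx_j/n$. Jensen's inequality gives $\sum_j(1+\log x_j)\le l\log(enr/l)$, and so
$$
\Psi_l(s)\ge\Psi(l/n,s)+R_n(s).
$$
Apart from $R_n$, all functions of $s$ in these two inequalities are Lipschitz on $[a,b]$ with constant $1/(2a)$. Averaging over $[a,b]$, letting $n\to\infty$ and then shrinking the interval proves (5.10) for $s>0$.

To include $s=0$, note that $h_j(s)-h_j(0)$ is the mutual information between $G$ and $A_j\varepsilon+\sqrt sG$, given $Z$. By data processing,
$$
0\le\Psi_j(s)-\Psi_j(0)\le h(f_s)-h(f).
$$
The right-hand side tends to zero as $s\downarrow0$, because entropy is upper semicontinuous under weak convergence with convergent second moments. This completes the proof of (5.10).

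#### 5.5.3. Verification of (S1)

Let $j\le k$ with $j/n\to\kappa$, and let $r(s)$ be a minimizer for $\Psi(\kappa,2s)$. Using $r(s)$ as a trial point for $\Psi(\kappa,s)$, we find from (5.4), (5.10) and (5.2) that

$$
\liminf_nJ_j(s)\ge\frac2s\,[\Psi(\kappa,2s)-\Psi(\kappa,s)]\ge\mathcal I(f_{2s+r(s)}). \tag{5.12}
$$

The right-hand side tends to $J$ as $s\downarrow0$. By the variance bound in Lemma 5.5, $h_Z(s)=h_k(s)+o_{\mathbb P}(n)$ for each $s>0$. Hence the same lower bound holds for $\mathcal I_Z(s)/n$ in probability, which is (S1).

#### 5.5.4. Verification of (S2)

We first show that, for a suitable $j$, the density $\varrho$ is nearly Gaussian even at $s=0$. Let $0<\eta<\kappa$ and $l=k-\lfloor\eta n\rfloor$. By (5.10), the average of $D_j(0)$ over $l\le j<k$ converges to
$$
\frac{\Psi(\kappa-\eta,0)-\Psi(\kappa,0)}\eta\ \ge\ \frac1{2\eta}\Big[\kappa\log\frac{er}\kappa-(\kappa-\eta)\log\frac{er}{\kappa-\eta}\Big],
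$$
where $r$ is a minimizer for $\Psi(\kappa-\eta,0)$. As $\eta\downarrow0$, the right-hand side tends to $\frac12\log(r_\kappa/\kappa)$. A diagonal argument gives $j=j_n<k$ with $j/n\to\kappa$ and
$$
\liminf_n d_j(0)\ge\tfrac12\log(2\pi e\tau_\kappa^2).
$$

Conditioning additionally on $G$ shows that $\varsigma_j(0)\le\varsigma_j(s)$. Averaging over $[s/2,s]$ and using Lemma 5.8, we get $\varsigma_j(0)\le\vartheta_j(s)+o(1)$. By (5.12), $\limsup_n\varsigma_j(0)\le(1-\kappa)/J=\tau_\kappa^2$. If $\bar x$ denotes the mean of $\varrho$ at $s=0$, it follows that

$$
\mathbb E\,D\big(\varrho\,\|\,\mathcal N(\bar x,\tau_\kappa^2)\big)=\frac12\log(2\pi\tau_\kappa^2)+\frac{\varsigma_j(0)}{2\tau_\kappa^2}-d_j(0)\to0. \tag{5.13}
$$

Next, put $\phi=\sqrt{g_{j,0}}$. Integrating first in the direction $w$, we have for $t\in\mathbb R$
$$
\mathbb E\int\phi(y)\,\phi(y+tw/\sqrt n)\,dy=\mathbb E\int\sqrt{\varrho(x)\,\varrho(x+t\|w\|/\sqrt n)}\,dx.
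$$
The last integral is Lipschitz in $\sqrt\varrho\in L^2$, uniformly in the shift. Also, $\|w\|^2/n\to1-\kappa$ in probability. By (5.13), the expression converges to $\exp(-t^2J/8)$.

Let $\hat\phi$ be the unitary Fourier transform of $\phi$. Given $z_1,\dots,z_j$, draw $\Xi$ from the symmetric probability density $|\hat\phi|^2$, independently of $z_{j+1}$. By Plancherel's theorem, the expression just considered is the characteristic function of $S_n=\Xi'w/\sqrt n$. Therefore $S_n$ converges weakly to $\mathcal N(0,J/4)$.

Put $T_n=\|\Xi\|^2/n$. Conditionally on $(\Xi,A_j)$, the variable $S_n$ has second moment $T_n$ and fourth moment at most $CT_n^2$. By the Paley–Zygmund inequality, $S_n^2\ge T_n/2$ with conditional probability bounded away from zero. Hence $T_n$ is tight. Moreover, for fixed $K$ and $M$,
$$
\mathbb E[T_n;T_n\le K]=\mathbb E[S_n^2;T_n\le K]\le\mathbb E\min(S_n^2,M)+CK^2/M.
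$$
Let $n\to\infty$ and then $M\to\infty$. A diagonal argument gives $K_n\to\infty$ such that
$$
\mathbb P(T_n>K_n)\to0,\qquad\limsup_n\mathbb E[T_n;T_n\le K_n]\le J/4.
$$

Let $\phi_1$ be the real function whose Fourier transform is the restriction of $\hat\phi$ to the centered ball of radius $\sqrt{nK_n}$. Put $\delta=1-\int\phi_1^2$, so that $\mathbb E\delta\to0$. Let $g^\circ$ be $\phi_1^2$ plus $\delta$ times the standard normal density. This is a probability density, and
$$
\|g^\circ-g_{j,0}\|_1\le2\sqrt\delta+\delta,\qquad
\mathbb E\,\mathcal I(g^\circ)\le4\,\mathbb E\!\int\|\nabla\phi_1\|^2+n\,\mathbb E\delta\le n(J+o(1)).
$$
Finally, let $\tilde g$ be the image of $g^\circ$ under $AA_j'$. This matrix has orthonormal rows and maps $A_j\varepsilon$ to $A\varepsilon$. It increases neither $L^1$ distance nor Fisher information. Thus (S2) holds, and Proposition 5.3 is proved. $\square$

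### 5.6. The remaining claims

*Proof of Theorem 2.1(ii).* As in Section 5.4, we may assume that $\lambda=O(\sqrt q)$, so that $\lambda=o(\sqrt n)$, and that the test is invariant. It suffices to show that

$$
\mathbb E\|g_\Delta-g_0\|_1\to0. \tag{5.14}
$$

Indeed, an invariant test that is valid at $f$ then has asymptotic level $\nu$ under $P_0$, and Section 5.4 applies.

Choose $q^\circ=o(n)$ with $q^\circ\to\infty$ and $\lambda^2/q^\circ\to0$. Consider an auxiliary model whose tested regressors $W^\circ$ are the last $q^\circ$ of the Gaussian vectors $z_1,\dots,z_k$. Its nuisance design $Z^\circ$ consists of $\iota$ and the other $z_j$, and has associated matrix $A^\circ$. By Proposition 5.3, this model satisfies (S1) and (S2) with the same $J$.

Apply Lemma 5.6 with $v_j=\pm(q^\circ)^{-1/2}$. The $\chi^2$-divergence of $P_1^*$ from $P_0$ is $\cosh(\lambda/q^\circ)^{q^\circ}-1\to0$, so $\|P_1-P_0\|_{TV}\to0$. Given $Z^\circ$, the matrix $P_{Z^\circ}W^\circ$ is independent of all variables involved and may be adjoined to them. Hence the laws of
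$$
\big(Z,\ A^\circ(\varepsilon+\sqrt\Delta\,W^\circ v)\big)\qquad\text{and}\qquad\big(Z,\ A^\circ\varepsilon+\sqrt\Delta\,G\big),
$$
with $G$ an independent standard normal vector, are at total variation distance $o(1)$. Multiply the second components by $A(A^\circ)'$. Since $A(A^\circ)'A^\circ=A$ and $AW^\circ=0$, this gives (5.14). $\square$

*Proof of Theorem 3.1.* Part (i) follows from Proposition 5.1 and (5.4).

For part (ii), we have $m/\sigma^2\le\mathcal I_Z(0)\le n\mathcal I(f)$, so we may assume that $\mathcal I_Z(0)/n\to J\in(0,\infty)$. Then (S2) holds with $\tilde g=g_0$.

Write $V=A\varepsilon^{(s)}$, where $\varepsilon^{(s)}$ has i.i.d. entries with density $f_s$. Let $Q_s$ be the diagonal matrix with entries $-(\log f_s)''(\varepsilon_i^{(s)})$. By Prékopa (1973), $f_s$ and $g_s$ are log-concave. Differentiating the marginal density shows that $H_s$ equals $A\,\mathbb E[Q_s|V]A'$ minus a conditional covariance matrix. Hence
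$$
0\preceq H_s\preceq A\,\mathbb E[Q_s|V]A',
$$
and therefore $\mathbb E\|H_s\|_F^2\le\mathbb E\|Q_s\|_F^2$. Integrating the second identity in (5.2) gives
$$
\mathcal I_Z(0)-\mathcal I_Z(s)\le n\,[\mathcal I(f)-\mathcal I(f_s)].
$$
This implies (S1). Propositions 5.1 and 5.2 now apply as in Section 5.1. $\square$

## Appendix A: Proofs of auxiliary results of Section 5

*Proof of Lemma 5.4.* Put $T=\omega'G$. The column span of $\mathsf W$ is generated by $G$ and by $q-1$ standard normal vectors that are independent of $(\omega,G)$. Therefore

$$
-m\log(1-R^2)=-m\log\Big(1-\frac{T^2}{\|G\|^2}\Big)+m\log\Big(1+\frac{\chi^2_{q-1}}{\chi^2_{m-q}}\Big) \tag{A.1}
$$

in distribution. The two $\chi^2$ variables are independent of each other and of $(\omega,G)$.

Assume that $\lambda_n/c_n\to\mu\in[0,\infty]$. If $\mu<\infty$, the first term in (A.1) is $T^2(1+o_{\mathbb P}(1))$. For fixed $q$, the sum then converges weakly to $\chi_q^2(\lim_n\lambda_n)$. For $q\to\infty$, the first term divided by $c_n$ tends to $\mu$ in probability. By the delta method, the second term is asymptotically standard normal after centering and division by $c_n$. The null case $\lambda_n=0$ identifies the critical value, so the power has the limits stated in the lemma. If $\mu=\infty$, the first term divided by $c_n$ diverges and the power tends to one.

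To identify these limits with those of $\pi_n(\lambda_n)$, apply the same calculation to a fixed $\omega$ and the matrix $\mathsf W_0+\sqrt{\lambda_n}\,\omega v'$. For this matrix, (5.6) is Hotelling's statistic and has exactly the $F_{q,m-q}(\lambda_n)$ distribution. This covers $\mu<\infty$, and monotonicity of $\pi_n$ covers $\mu=\infty$. $\square$

*Proof of Lemma 5.5.* By (5.1), for every $y\in\mathbb R^m$,

$$
\log g_s(V)-\log g_s(V+y)\le\psi_s'y+\|y\|^2/(2s). \tag{A.2}
$$

Fix $Z$ and write $V=A\varepsilon^{(s)}$, where $\varepsilon^{(s)}$ has i.i.d. entries with density $f_s$. Resampling the $i$-th entry adds $\delta_ia_i$ to $V$, where $a_i$ is the $i$-th column of $A$. We have $\|a_i\|\le1$ and $\mathbb E\delta_i^4\le C$. By (5.1) and Jensen's inequality, $\mathbb E(\psi_s'a_i)^4\le3/s^2$. The one-sided Efron–Stein inequality (Boucheron, Lugosi and Massart, 2013, Theorem 3.1) and (A.2) now give
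$$
\operatorname{Var}[\log g_s(V)|Z]\le\sum_i\mathbb E\Big[\big(|\delta_i\,\psi_s'a_i|+\delta_i^2/(2s)\big)^2\,\Big|\,Z\Big]\le Cn/s^2.
$$

Under (A3), resampling one column changes $h_Z(s)$ by at most the length of the interval (5.5), which is at most $\sigma^2/(2s)$. A second application of the Efron–Stein inequality gives $\operatorname{Var}h_Z(s)\le Cn/s^2$. Consequently, $\operatorname{Var}\log g_s(V)\le Cn/s^2$ unconditionally.

Put $\delta=n^{-1/4}$, $s^+=(\sqrt s+\delta)^2$ and $V^+=V+\delta G$. By (A.2) and $\log x\le x$,
$$
\delta\,\psi_s'G\ \ge\ \big[\log g_s(V)-\log g_{s^+}(V^+)\big]-\Big[\frac{g_s}{g_{s^+}}(V^+)+\frac{\delta^2\|G\|^2}{2s}\Big].
$$
The first bracket has mean at least $\delta\sqrt s\,\bar{\mathcal I}(s^+)$, by (5.2), and standard deviation at most $C\sqrt n/s$. The second bracket is non-negative and has mean at most $C\sqrt n/s$. Since $\mathbb E\psi_s'G/\sqrt s=\bar{\mathcal I}(s)$, we obtain
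$$
\begin{aligned}
\mathbb E\big|\psi_s'G/\sqrt s-\bar{\mathcal I}(s)\big|&=2\,\mathbb E\big(\psi_s'G/\sqrt s-\bar{\mathcal I}(s)\big)_-\\
&\le2\big[\bar{\mathcal I}(s)-\bar{\mathcal I}(s^+)\big]+Cn^{3/4}s^{-3/2}.
\end{aligned}
$$
The same bound holds for $\|\psi_s\|^2=\mathbb E[\psi_s'G/\sqrt s\,|V,Z]$, by Jensen's inequality.

Finally, $s^+-s\le C\delta$ and $\bar{\mathcal I}$ is non-increasing. So the integral of $\bar{\mathcal I}(s)-\bar{\mathcal I}(s^+)$ over $[a,S]$ is at most $C\delta\bar{\mathcal I}(a)\le Cn^{3/4}/a$. $\square$

*Proof of Lemma 5.7.* We use a Hermite expansion, as is common for distributions with a hidden direction (cf. Diakonikolas, Kane and Stewart, 2017). Let $\ell_d$ and $\ell_d^*$ be the projections of $\ell$ and $\ell^*$ onto the Hermite polynomials of degree $d$ in $L^2(\gamma)$. Choose $a$ with $\lambda\le a^2\sim\lambda$ and $\ell\le e^{a^2/2}$. We first show that, for fixed $d\ge1$,

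$$
\|\ell_d-\ell_d^*\|_2^2=o(\lambda^d). \tag{A.3}
$$

Let $Q$ be an element of the $d$-th Hermite space with $\|Q\|_2=1$. Then $\int\|\nabla^iQ\|_F^2\,d\gamma=d!/(d-i)!$, and $\nabla^dQ$ is constant. By Markov's inequality, the set
$$
E=\Big\{x:\sum_{i<d}\|\nabla^iQ(x)\|_F^2\le2d\cdot d!\Big\}
$$
has $\gamma(E)\ge1/2$. With $\delta(x)$ the distance from $x$ to $E$, Taylor's formula gives
$$
|Q(x)|\le\delta(x)^d/\sqrt{d!}+C_d(1+\delta(x))^{d-1}.
$$

Gaussian isoperimetry gives $\gamma(\delta>y)\le e^{-y^2/2}$. Under $\ell\,d\gamma$, the event $\{\delta>a+y\}$ therefore has probability at most $e^{-y^2/2}$ for $y\ge0$. It follows that $\int Q\ell\,d\gamma\le a^d/\sqrt{d!}+O(a^{d-1})$, uniformly in $Q$ and $m$. Thus
$$
\|\ell_d\|_2^2\le(1+o(1))\lambda^d/d!.
$$

On the other hand, $\ell_d^*(x)=\lambda^{d/2}\mathrm{He}_d(\omega'x)/d!$, where $\mathrm{He}_d$ is the monic Hermite polynomial. Hence $\|\ell_d^*\|_2^2=\lambda^d/d!$. The support condition on $\ell$ gives
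$$
\langle\ell_d,\ell_d^*\rangle=\int\ell_d^*\,\ell\,d\gamma\ge(1-o(1))\lambda^d/d!.
$$
These three relations imply (A.3).

Next, for $t\in[0,1]$, Gaussian hypercontractivity (see Gross, 1975) gives
$$
\sum_dt^d\|\ell_d\|_2^2\le\|\ell\|_{1+t}^2\le e^{a^2t}.
$$
So the function $S(t)=\sum_{d\ge1}t^d\|\ell_d-\ell_d^*\|_2^2$ satisfies $S(t)\le4e^{a^2t}$.

Let $\tilde v$ be an independent copy of $v$, and put $\rho=v'\tilde v$. The expectation in the lemma equals $\sum_{d\ge1}\mathbb E[\rho^d]\,\|\ell_d-\ell_d^*\|_2^2$, which is at most $\mathbb ES(|\rho|)$. The variable $\rho$ is a Rademacher sum with coefficients $v_j^2$. Therefore $\lambda\rho=O_{\mathbb P}(1)$ and
$$
\mathbb ES(|\rho|)^2\le32\exp\Big(2a^4\sum_jv_j^4\Big)=O(1).
$$

For $t\le M/\lambda\le1/2$, the terms of $S(t)$ with $d>d_0$ sum to at most $2^{-d_0}S(2t)\le2^{2-d_0}e^{2a^2M/\lambda}$. The remaining terms tend to zero by (A.3). Thus $S(|\rho|)\to0$ in probability, and uniform integrability finishes the proof. $\square$

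*Proof of Lemma 5.8.* We begin with a deterministic observation. Fix $s>0$. Let $\varrho_n$ be convolutions of probability measures on $\mathbb R$ with $\mathcal N(0,s)$, with bounded fourth moments. Suppose that $\vartheta_n\to\vartheta\in(0,\infty)$ and

$$
\int\min\{1,|(\log\varrho_n)''+1/\vartheta_n|\}\,\varrho_n\to0. \tag{A.4}
$$

Then $\operatorname{Var}(\varrho_n)\to\vartheta$ and $h(\varrho_n)\to\frac12\log(2\pi e\vartheta)$.

To see this, pass to a subsequence along which the mixing measures converge weakly. Then $\varrho_n$ converges pointwise, with all its derivatives, to a positive density. By Fatou's lemma and (A.4), this density is Gaussian with variance $\vartheta$. The variances converge by uniform integrability, which also gives the upper bound on entropy. The lower bound follows from Fatou's lemma applied to the non-negative functions $-\varrho_n\log(\sqrt{2\pi s}\,\varrho_n)$.

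Now take any sequence $j=j_n<k$, and let $\psi_s,H_s$ refer to $g_{j,s}$. By (5.1),
$$
\operatorname{tr}H_s=\|\psi_s\|^2+\big(m_j-\mathbb E[\|G\|^2|V,A_j]\big)/s.
$$
By (5.2) and (5.4), $\int_a^S\mathbb E\|H_s\|_F^2\,ds\le n/a$. Together with Lemma 5.5, these facts imply that
$$
n^{-1}\mathbb E|\operatorname{tr}H_s-nJ_j(s)|+n^{-2}\mathbb E\|H_s\|_F^2\to0
$$
in $L^1([a,S])$. Along a subsequence, the convergence holds for almost every $s$. Fix such an $s$.

The vector $z_{j+1}$ is independent of $(A_j,H_s)$. Given these, $w'H_sw$ has mean $\operatorname{tr}H_s$ and variance at most $C\|H_s\|_F^2$. Similarly, $\|w\|^2$ has mean $m_j$ and variance $O(n)$. Hence
$$
-(\log\varrho)''(\bar w'V)=\bar w'H_s\bar w=1/\vartheta_j(s)+o_{\mathbb P}(1).
$$
This means that the integral in (A.4), with $\varrho$ and $\vartheta_j(s)$, tends to zero in probability. Also, $\mathbb E\int x^4\varrho(x)\,dx=\mathbb E(\bar w'V)^4\le C$.

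The deterministic observation now shows that $\operatorname{Var}(\varrho)-\vartheta_j(s)$ and $h(\varrho)-\frac12\log(2\pi e\vartheta_j(s))$ tend to zero in probability. Both are uniformly integrable, because $\operatorname{Var}(\varrho)$ is bounded in $L^2$ and
$$
\tfrac12\log(2\pi es)\le h(\varrho)\le\tfrac12\log(2\pi e\operatorname{Var}(\varrho)).
$$
So the integrand in the lemma tends to zero for almost every $s$. It is bounded on $[a,S]$, and dominated convergence completes the proof. $\square$

## Appendix B: Properties of the effective variance

*Proof of Proposition 2.2.* The bound $h(f_r)\ge\max\{h(f),\frac12\log(2\pi er)\}$ shows that (2.2) diverges as $r\to0$ and as $r\to\infty$. Hence a minimizer exists, and by (5.2) it solves $r\mathcal I(f_r)=\kappa$.

If $r$ and $r'$ are minimizers for $\kappa<\kappa'$, adding the two minimality inequalities gives $r\le r'$. The open intervals between the smallest and the largest minimizer are therefore disjoint for different $\kappa$. At most countably many of them are non-empty.

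Now use (5.1) and (5.2) in dimension one. If $f$ is log-concave, then $0\le H_r<1/r$ and $\mathbb EH_r>0$. Thus
$$
\frac d{dr}\big(r\mathcal I(f_r)\big)=\mathbb E[H_r(1-rH_r)]>0,
$$
and the minimizer is unique. This proves (i).

The first order condition gives $\tau_\kappa^2=1/\mathcal I(f_r)-r$ at $r=r_\kappa$. The Cramér–Rao inequality bounds this by $\sigma^2$, with equality if and only if $f_r$, and hence $f$, is Gaussian. The same argument with $r=0$ covers $\kappa=0$. This proves (iii).

The function $1/\mathcal I(f_r)-r$ has derivative $\mathbb EH_r^2/(\mathbb EH_r)^2-1\ge0$, so $\tau_\kappa^2$ is non-decreasing. Since $r_\kappa=\kappa\tau_\kappa^2/(1-\kappa)$, we have $r_\kappa\to0$ as $\kappa\downarrow0$ and $r_\kappa\to\infty$ as $\kappa\uparrow1$. The first limit in (ii) follows.

For the second limit, let $M(r)=\mathbb E\operatorname{Var}[\varepsilon_1|\varepsilon_1+\sqrt rN]$, where $N$ is an independent standard normal variable. By (5.1), $M(r)=r-r^2\mathcal I(f_r)$. Since $M(r)\to\sigma^2$ as $r\to\infty$, we get $1/\mathcal I(f_r)-r=rM(r)/(r-M(r))\to\sigma^2$. $\square$

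*Details for Remark 2.4.* Up to a shift, $f_r(x)=e^{r/2-x}\Phi((x-r)/\sqrt r)$. Direct calculation gives
$$
r\mathcal I(f_r)=\sqrt r\,e^{-r/2}\int e^{-\sqrt r\,y}\,\frac{\Phi'(y)^2}{\Phi(y)}\,dy-r\ \sim\ c\sqrt r\qquad(r\downarrow0).
$$
The density is log-concave, so every $\kappa\in(0,1)$ is regular. As $\kappa\downarrow0$ we obtain $r_\kappa\sim\kappa^2/c^2$, and hence $\tau_\kappa^2\sim\kappa/c^2$.

*Details for Remark 2.5.* If every $\kappa\in(0,1)$ were regular, then $\kappa\mapsto r_\kappa$ would be a continuous increasing bijection onto $(0,\infty)$, with inverse $r\mapsto r\mathcal I(f_r)$. For the stated mixture, as $\delta\downarrow0$, the value of $r\mathcal I(f_r)$ at $r=\sqrt\delta$ tends to one, while its value at $r=1$ tends to a limit below one. So this function is not increasing for small $\delta$, and some $\kappa$ has two minimizers. By the monotonicity of minimizers, $r_\kappa$ and $\tau_\kappa^2$ jump there.
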